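\documentclass{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\p}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spe}{sp}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\numberwithin{equation}{section}

\title{Stable irrationality of double covers of quadrics in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $n\geqslant 3$ the double cover of a smooth complex $n$-dimensional quadric ramified over a very general quartic section is not retract rational. Moreover, it is not stably birational to any variety of smaller dimension. Both facts follow from a stronger one: every uniruling of this variety has even degree. The same holds for the double cover of any projective variety of dimension at least $3$ ramified over a very general section of even degree at least $4$, with the possible exception of quartic double spaces.
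\end{abstract}

\maketitle

\section{Introduction}

A variety $X$ is \emph{stably rational} if $X\times\p^m$ is rational for some $m$. It is \emph{retract rational} if the identity of a dense open subset of $X$ factors through an open subset of a projective space. The first property implies the second. Artin and Mumford \cite{AM} found a nodal quartic double solid that has neither property, because the third cohomology group of its resolution has torsion. By the specialization method of Voisin \cite{Voisin} and Colliot-Th\'el\`ene and Pirutka \cite{CTP}, one such singular example rules out both properties for a very general member of the whole family.

A \emph{double quadric} is a double cover of a smooth quadric $Q\subset\p^{n+1}$ ramified over its intersection with a quartic. Smooth double quadrics of dimension $n\geqslant 3$ are Fano varieties of index $n-2$ and genus $3$. For $n=3$, a nodal double quadric with an Artin--Mumford obstruction was given by Przyjalkowski and Shramov \cite{PS}. Kuznetsova \cite{Kuznetsova} studied such threefolds by means of even sets of nodes and found further families. These examples show that a very general three-dimensional double quadric is not stably rational. Quartic hypersurfaces specialize to double quadrics by a construction of Mori \cite{Mori}, so the same follows for quartic threefolds; see \cite{Voisin26} for a recent application to their stable birational types. In dimension $4$, double quadrics are treated implicitly in Totaro's proof of the stable irrationality of quartic fourfolds \cite{Totaro}.

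For hypersurfaces the restriction on the dimension has recently disappeared. Building on the work of Schreieder \cite{Schreieder}, Hotchkiss \cite{Hotchkiss} proved that a very general hypersurface of degree at least $5$ and of any positive dimension has no decomposition of the diagonal, and hence is not retract rational. B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ} proved the same for quartics. These theorems do not imply anything about double quadrics, since obstructions pass from the special fibre to the general one and not the other way.

In this paper we treat double quadrics of all dimensions at once, using the following obstruction.

\begin{defin}\label{def:odd}
A variety $X$ of dimension $n\geqslant 1$ over a field $K$ is \emph{oddly uniruled} if there are a $K$-variety $D$ of dimension $n-1$ and a dominant rational map $D\times\p^1\dashrightarrow X$ of odd degree.
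\end{defin}

\begin{theorem}\label{thm:main}
Let $V\subset\p^N$ be a complex projective variety of dimension $n\geqslant 3$ and let $d\geqslant 2$. If $V$ is a linear subspace, assume that $d\geqslant 3$. Let $X$ be the double cover of $V$ ramified over its intersection with a very general hypersurface of degree $2d$. Then $X$ is not oddly uniruled.
\end{theorem}

A short argument with degrees of self-maps turns this into a statement of stable birational geometry.

\begin{corollary}\label{cor:quadrics}
For every $n\geqslant 3$, a very general complex double quadric of dimension $n$ is not ruled, is not retract rational, and is not stably birational to any variety of dimension less than $n$. In particular, it is not stably rational. The same holds for every variety $X$ as in Theorem~\textup{\ref{thm:main}}.
\end{corollary}

As in dimension $3$, Mori's construction carries the result over to hypersurfaces.

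\begin{corollary}\label{cor:hypersurfaces}
A very general complex hypersurface of dimension $n\geqslant 3$ and degree at least $4$ is not oddly uniruled, and it satisfies all the conclusions of Corollary~\textup{\ref{cor:quadrics}}.
\end{corollary}

The failure of retract rationality in Corollary \ref{cor:hypersurfaces} is due to \cite{Hotchkiss} and \cite{BBPZ}; our proof of it is different. We do not recover their statement on the decomposition of the diagonal, and we make no such claim for double quadrics. Theorem \ref{thm:main} also leaves out quartic double spaces, for which see \cite{Voisin} and \cite{HPT} in dimensions $3$ and $4$.

To prove Theorem \ref{thm:main} we degenerate $X$ to a variety fibred over an elliptic curve $E$, whose generic fibre is a cubic hypersurface. Rational curves on this variety lie in the fibres. So it is enough to show that this cubic is not oddly uniruled over $\CC(E)$. We show that its diagonal is \emph{essential}: it does not vanish modulo $2$ on the square of any dense open subset, see Definition \ref{def:essential}. The key point is that this property survives a step which raises the dimension by one.

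\begin{proposition}\label{prop:twist}
Let $K$ be a field of characteristic $0$, let $n\geqslant 2$, and let $\varphi$ be a regular function on an open subset $A\subset\A^n_K$. Assume that the zero scheme $B$ of $\varphi$ is a geometrically integral divisor with essential diagonal. Then
\[
Y=\{cy^2=\varphi\}\subset (A\times\A^1)_{K((c))}
\]
is a geometrically integral variety over $K((c))$ with essential diagonal.
\end{proposition}

Each application of Proposition \ref{prop:twist} uses a new parameter $c$, while the curve $E$ provides only one. We avoid this difficulty by using the polynomial $c_0y_0^2+c_1y_0y_1^2+\dots+c_my_{m-1}y_m^2$. Up to rescaling of the variables, it depends only on the product $c_0c_1^{-2}c_2^4\cdots c_m^{(-2)^m}$. The curve $E$ itself appears as the cuspidal edge of a quartic section of a quadric cone.

Several of the ideas have earlier sources. The use of specialization to control degrees of unirulings is due to Koll\'ar \cite{Kollar}, who worked in positive characteristic. Its relation to degrees of self-maps was exploited by Chen and Stapleton \cite{CS}. The diagonal modulo a closed subset is studied by Lange and Schreieder \cite{LS}, and parities of correspondences are the basis of the incompressibility theorem of Karpenko and Merkurjev \cite{KM}. Inductions over iterated Laurent series fields were applied to cubics by Colliot-Th\'el\`ene \cite{CT}. A weighted blow-up along the singular locus of a degenerate quartic is also used in \cite{BBPZ}, where it produces a quadric bundle over a rational base.

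\medskip

Section \ref{sec:prelim} collects the properties of odd unirulings and essential diagonals. Proposition \ref{prop:twist} is proved in Section \ref{sec:twist}. In Section \ref{sec:fibration} we apply it to a cubic fibration over an elliptic curve, and in Section \ref{sec:cone} we obtain this fibration as a degeneration of a double cover of a quadric cone. The theorem and its corollaries are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}\label{subsec:conventions}
All fields, including residue fields of valuations, have characteristic $0$. Varieties are integral. We write $\kk=\bigcup_{r\geqslant 1}\CC((t^{1/r}))$ for the field of Puiseux series, with its $t$-adic valuation.

Let $V\subset \p^N$ be defined over a countable algebraically closed subfield $k_0\subset\CC$. We call a hypersurface \emph{very general} if the coefficients of its equation are algebraically independent over $k_0$. The fields $\kk$ and $\CC$ are algebraically closed and have the same uncountable cardinality. Hence any very general equation over $\kk$ is taken to any very general equation of the same degree over $\CC$ by a $k_0$-isomorphism $\kk\cong\CC$. It is therefore enough to prove Theorem \ref{thm:main} for one very general hypersurface over $\kk$.

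We need the reciprocity law for the tame symbol, see \cite[\S 49]{EKM}. Let $W$ be a normal integral scheme of finite type over a field or over $K[[c]]$, and let $g$ and $g'$ be non-zero rational functions on $W$. Then the following equality of cycles holds, where $D$ runs over the prime divisors of $W$:
\begin{equation}\label{eq:reciprocity}
\sum_D \dv_D\left(\left.\frac{g^{v_D(g')}}{(g')^{v_D(g)}}\right|_D\right)=0.
\end{equation}
We also use freely that under a finite surjective morphism the divisor of a function pushes forward to the divisor of its norm \cite[Proposition 1.4 and \S 20.1]{Fulton}.

\subsection{Unirulings of odd degree}
A $K$-variety $X$ is oddly uniruled if and only if $K(X)$ has a finite extension of odd degree of the form $L_0(\tau)$, where $K\subset L_0$ and $\tau$ is transcendental over $L_0$. This property specializes.

\begin{lemma}[{cf. \cite{Kollar}}]\label{lem:specialization}
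Let $X$ be a variety over $\kk$ and let $Z$ be a complex variety, both of dimension $n$. Assume that the valuation of $\kk$ extends to a valuation $v$ of $\kk(X)$ with residue field $\CC(Z)$. If $X$ is oddly uniruled, then so is $Z$.
\end{lemma}

\begin{proof}
Let $L=L_0(\tau)$ be an extension of $\kk(X)$ of odd degree as above. The residue characteristic is $0$, so $[L:\kk(X)]=\sum_w e_wf_w$, see \cite[Chapter VI, \S 12]{ZS}. Here $w$ runs over the extensions of $v$ to $L$, and $e_w$ and $f_w$ are the ramification index and the residue degree. Choose $w$ with $f_w$ odd, and let $\overline{L}_0\subset\overline{L}$ be the residue fields of $L_0\subset L$.

The transcendence degree of $\overline{L}$ over $\CC$ is $n$, and that of $\overline{L}_0$ is at most $n-1$. Ohm's ruled residue theorem \cite{Ohm} states that for any valuation of $L_0(\tau)$ the residue field is either algebraic over $\overline{L}_0$ or simple transcendental over a finite extension of $\overline{L}_0$. We are in the second case. Since $[\overline{L}:\CC(Z)]=f_w$ is odd, $Z$ is oddly uniruled.
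\end{proof}

The next lemma connects odd unirulings with stable birational geometry.

\begin{lemma}\label{lem:retract}
Let $X$ be a complex variety of dimension $n\geqslant 1$. If $X$ is retract rational, or stably birational to a variety of dimension less than $n$, then $X$ is oddly uniruled.
\end{lemma}

\begin{proof}
We may assume that $X$ is smooth and projective. In both cases there are a variety $T$ of dimension less than $n$, dense open subsets $U\subset X$ and $U'\subset T\times\A^r$, and morphisms $i=(i_1,i_2)\colon U\to U'$ and $\rho\colon U'\to X$ such that $\rho\circ i$ is the inclusion. Fix $x_0\in U$ and set
\[
\Psi_\lambda(x)=\rho\big(i_1(x),\ \lambda i_2(x)+(1-\lambda)i_2(x_0)\big).
\]
This defines a rational map $\Psi\colon X\times\p^1\dashrightarrow X$ which is regular along $\{x_0\}\times\A^1$. The map $\Psi_1$ is the identity. The map $\Psi_0$ factors through $T$, so it has degree $0$.

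Resolve $\Psi$ by a sequence of blow-ups $W\to X\times\p^1$ with smooth centres. The fibres of $W$ over $0$ and $1$ are rationally equivalent, so they have the same image in $\CH_n(X)=\ZZ$. Each of them is the sum of the strict transform of $X\times\{\lambda\}$ and an integral combination of exceptional divisors. The strict transforms contribute $0$ and $1$. Hence some exceptional divisor has odd degree over $X$. All exceptional divisors are ruled, and the assertion follows.
\end{proof}

\subsection{Essential diagonals}
For a geometrically integral variety $Y$ of dimension $n\geqslant 1$ over a field $K$ we put
\[
N(Y)=\varinjlim_U \CH_n(U\times_K U)/2,
\]
where $U$ runs over the dense open subsets of $Y$. Call a subvariety of $Y\times Y$ \emph{degenerate} if it fails to dominate at least one of the two factors. By the localization sequence, $N(Y)$ is the quotient of $\CH_n(Y\times Y)/2$ by the classes of degenerate subvarieties.

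\begin{defin}\label{def:essential}
The variety $Y$ has \emph{essential diagonal} if the class of the diagonal $\Delta_Y$ in $N(Y)$ is non-zero.
\end{defin}

This is a birational property of $Y$.

\begin{lemma}\label{lem:essential}
The following assertions hold.
\begin{enumerate}
\item If $Y_{K'}$ has essential diagonal for some field extension $K'/K$, then so does $Y$.
\item A variety with essential diagonal is not oddly uniruled.
\item A complex elliptic curve has essential diagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
A relation in $\CH_n(U\times U)/2$ remains valid over $K'$, which gives (1).

If $Y$ is oddly uniruled, then there is a finite morphism $Z\to U$ of odd degree, where $Z\subset D\times\A^1$ and $U\subset Y$ are dense open subsets. The diagonal of $D\times\A^1$ is the divisor of the function $\tau-\tau'$ on $\Delta_D\times\A^2$. Thus $\Delta_Z=0$ in $\CH_n(Z\times Z)$. Its push-forward to $U\times U$ is an odd multiple of $\Delta_U$, which gives (2).

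For an elliptic curve $C$, degenerate curves in $C\times C$ act as zero on $H^1(C,\ZZ/2)$, while the diagonal acts as the identity. This gives (3).
\end{proof}

\section{Twisted double covers}\label{sec:twist}

In this section we prove Proposition \ref{prop:twist} and keep its notation. Put $R=K[[c]]$ and $K'=K((c))$. The function $\varphi$ has a simple zero along $B$, so $Y$ is geometrically integral. It has dimension $n$, and the projection $\pi\colon Y\to A_{K'}$ is finite. We write $y_1,y_2$ and $\varphi_1,\varphi_2$ for the pull-backs of $y$ and $\varphi$ from the two factors of a product.

\subsection{Specialization to the branch divisor}
For a subvariety $\Gamma\subset (A\times A)_{K'}$, let $\spe(\Gamma)$ be the divisor of $c$ on the closure of $\Gamma$ in $(A\times A)_R$. This is a cycle on $A\times A$ of the same dimension as $\Gamma$, possibly zero. We extend $\spe$ linearly.

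Let $\Theta$ be an $(n-1)$-cycle on $Y\times Y$. Take the cycle $\spe((\pi\times\pi)_*\Theta)$, discard the components that do not lie in $B\times B$, and denote the class of the remaining cycle by
\[
S(\Theta)\in N(B).
\]
The homomorphism $S$ is defined on cycles, and it does not respect rational equivalence in general. It does so on degenerate subvarieties.

\begin{lemma}\label{lem:S}
Let $W\subset Y\times Y$ be a degenerate subvariety of dimension $n$, and let $g$ be a non-zero rational function on $W$. Then $S(\dv_W(g))=0$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $W$ does not dominate the second factor. Let $\mathcal{W}$ be the normalization in the field $K'(W)$ of the closure of $(\pi\times\pi)(W)$ in $(A\times A)_R$. It is finite over $(A\times A)_R$ and flat over $R$, and its generic fibre is the normalization of $W$. Let $W_i$ be the components of its special fibre and let $v_i$ be the corresponding valuations. Put
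\[
m_i=v_i(c),\qquad g_i=\left.\left(g^{m_i}c^{-v_i(g)}\right)\right|_{W_i}.
\]
Apply \eqref{eq:reciprocity} to the functions $g$ and $c$ on $\mathcal{W}$. It shows that $\spe((\pi\times\pi)_*\dv_W(g))$ is the sum of the push-forwards to $A\times A$ of the cycles $\dv_{W_i}(g_i)$. We check that each summand contributes zero to $N(B)$.

Let $V_i\subset A\times A$ be the image of $W_i$; it has dimension $n$. Let $T_i\subset A$ be the closure of its second projection. The second projection of $(\pi\times\pi)(W)$ has dimension at most $n-1$, and $T_i$ lies in the special fibre of its closure in $A_R$. Thus $T_i$ is irreducible of dimension at most $n-1$. There are three cases.

If $T_i\neq B$, then no subvariety of $V_i\cap(B\times B)$ dominates the second factor $B$. So the contribution is zero.

If $V_i\subset B\times B$, then the contribution is the divisor of the norm of $g_i$. It is rationally equivalent to zero on $B\times B$.

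In the remaining case $V_i\subset A\times B$ and $\varphi_1$ does not vanish identically on $V_i$. The equation $cy_1^2=\varphi_1$ then gives $m_i=-2v_i(y_1)$. Hence $m_i$ is even and the function $h=g^{m_i/2}y_1^{v_i(g)}$ satisfies $v_i(h)=0$. On $W_i$ we get
\[
g_i=h^2\varphi_1^{-v_i(g)}.
\]
So modulo $2$ the contribution is a multiple of $\dv_{V_i}(\varphi_1)$. The class of this cycle is the image of $[V_i]$ under the Gysin map
\[
\CH_n(A\times B)\to\CH_{n-1}(B\times B)
\]
of the Cartier divisor $\{\varphi_1=0\}$, see \cite[\S 2.6]{Fulton}. Since $A$ is open in $\A^n$, the group $\CH_n(A\times B)$ is generated by the classes of $A\times\{b\}$ for closed points $b\in B$, see \cite[Propositions 1.8 and 1.9]{Fulton}. Their images are the classes of $B\times\{b\}$. These vanish in $N(B)$ because $\dim B\geqslant 1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:twist}}
We cut a hypothetical relation for the diagonal by a divisor $\{y_1=\lambda\}$ and apply $S$ to the result.

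\begin{proof}[Proof of Proposition \textup{\ref{prop:twist}}]
Assume that the diagonal of $Y$ is not essential. Then there is an equality of $n$-cycles on $Y\times Y$
\begin{equation}\label{eq:relation}
\Delta_Y=\sum_j (\nu_j)_*\dv_{M_j}(g_j)+\sum_k\Gamma_k+2\Theta.
\end{equation}
Here $\nu_j\colon M_j\to Y\times Y$ are normalizations of subvarieties of dimension $n+1$, and $\Gamma_k$ are degenerate subvarieties.

Consider the following finite list of varieties: $\Delta_Y$, the $\Gamma_k$, the components of $\Theta$, the $M_j$, and the components of the cycles $\dv_{M_j}(g_j)$. Since $K$ is infinite, there is $\lambda\in K$ such that $y_1-\lambda$ does not vanish identically on any of them. For a variety $\Gamma$ on which $y_1-\lambda$ is not identically zero, put $\Gamma^\lambda=\dv_\Gamma(y_1-\lambda)$, and extend this operation linearly. It commutes with finite push-forwards.

The reciprocity law \eqref{eq:reciprocity} for $g_j$ and $y_1-\lambda$ gives
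\[
\big(\dv_{M_j}(g_j)\big)^\lambda=\sum_D v_D(y_1-\lambda)\,\dv_D(g_j|_D),
\]
where $D$ runs over the components of $\{y_1=\lambda\}$ in $M_j$. The image of such a component in $Y\times Y$ does not dominate the first factor. Hence the push-forward of the right-hand side is a sum of divisors of functions on degenerate subvarieties of dimension $n$. Each cycle $\Gamma_k^\lambda$ is also the divisor of a function on such a subvariety. By \eqref{eq:relation} and Lemma \ref{lem:S} we obtain $S(\Delta_Y^\lambda)=0$.

On the other hand, the push-forward of $\Delta_Y^\lambda$ is the divisor of $\varphi-c\lambda^2$ on the diagonal of $A_{K'}$. Its specialization is the divisor of $\varphi$ on the diagonal of $A$, which is $\Delta_B$. Thus $\Delta_B=0$ in $N(B)$, contrary to the assumption on $B$.
\end{proof}

\section{A cubic fibration over an elliptic curve}\label{sec:fibration}

For $m\geqslant 0$ put
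\[
P_m=y_0^2+y_0y_1^2+y_1y_2^2+\dots+y_{m-1}y_m^2.
\]
We first show that one parameter is enough to iterate Proposition \ref{prop:twist} any number of times.

\begin{lemma}\label{lem:chain}
Let $a$ be an odd integer and let $m\geqslant 0$. Then the hypersurface
\begin{equation}\label{eq:chain}
\xi^2+\zeta^3+1=s^aP_m(y_0,\dots,y_m)
\end{equation}
in $\A^{m+3}$ over $\CC((s))$ is geometrically integral and has essential diagonal.
\end{lemma}

\begin{proof}
Put $K_{-1}=\CC$, $f_{-1}=\xi^2+\zeta^3+1$ and $y_{-1}=1$. For $0\leqslant j\leqslant m$ define
\[
K_j=K_{j-1}((c_j)),\qquad f_j=f_{j-1}-c_jy_{j-1}y_j^2.
\]
Let $Y_j\subset\A^{j+3}_{K_j}$ be the hypersurface $\{f_j=0\}$. By induction $f_j$ is geometrically irreducible, because $f_{j-1}$ is geometrically irreducible and coprime to $y_{j-1}$. The curve $Y_{-1}$ has essential diagonal by Lemma \ref{lem:essential}(3). Proposition \ref{prop:twist}, applied to $A=\{y_{j-1}\neq 0\}$ and $\varphi=f_{j-1}/y_{j-1}$, passes this property from $Y_{j-1}$ to $Y_j$. Thus $Y_m$ has essential diagonal. By Lemma \ref{lem:essential}(1), it remains to find an embedding $\CC((s))\subset K_m$ after which \eqref{eq:chain} becomes isomorphic to $Y_m$.

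The integer $\ell=\sum_{j=0}^m(-2)^j$ is odd. Choose positive integers $n_0,\dots,n_m$ such that
\[
a\ell n_j\equiv(-2)^j \pmod{2^{m+1}}.
\]
The substitution $s=\prod_j c_j^{n_j}$ defines an embedding $\CC((s))\subset K_m$, since $n_m>0$. By the choice of the $n_j$, there is a Laurent monomial $\lambda_m$ in $c_0,\dots,c_m$ with
\begin{equation}\label{eq:lambda}
s^{a\ell}\lambda_m^{2(-2)^m}=\prod_{j=0}^m c_j^{(-2)^j}.
\end{equation}
Define $\lambda_{m-1},\dots,\lambda_0$ successively by $s^a\lambda_{j-1}\lambda_j^2=c_j$, and replace each $y_j$ by $\lambda_jy_j$. The right-hand side of \eqref{eq:chain} becomes $\sum_{j=0}^m c_j'y_{j-1}y_j^2$, where $c'_0=s^a\lambda_0^2$ and $c'_j=s^a\lambda_{j-1}\lambda_j^2=c_j$ for $j\geqslant 1$. In the product $\prod_j (c'_j)^{(-2)^j}$ the factors $\lambda_0,\dots,\lambda_{m-1}$ cancel, and what remains is the left-hand side of \eqref{eq:lambda}. Hence $c_0'=c_0$ as well.
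\end{proof}

Let $E$ be the smooth projective plane cubic with affine equation
\begin{equation}\label{eq:E}
sx^2+x+s^2=0.
\end{equation}
Let $Z_m$ be a complex variety with a dominant map to $E$ whose generic fibre is the hypersurface
\begin{equation}\label{eq:Z}
\xi^2-\tfrac12\, sx\,\zeta^3+s^6=s\,P_m(y_0,\dots,y_m)
\end{equation}
in $\A^{m+3}$ over $\CC(E)$. The dimension of $Z_m$ is $m+3$.

\begin{proposition}\label{prop:Z}
For every $m\geqslant 0$ the variety $Z_m$ is not oddly uniruled.
\end{proposition}

\begin{proof}
The function $s$ is a local parameter at the point $(0,0)\in E$, and $x=-s^2+\dots$ there. This gives an embedding $\CC(E)\subset\CC((s))$ under which $-sx/2=(s\gamma)^3$ for a unit $\gamma\in\CC[[s]]$. Replace $\xi$ by $s^3\xi$ and $\zeta$ by $s\zeta/\gamma$, and divide by $s^6$. This turns \eqref{eq:Z} into \eqref{eq:chain} with $a=-5$. By Lemmas \ref{lem:chain} and \ref{lem:essential}, the generic fibre \eqref{eq:Z} is geometrically integral and is not oddly uniruled over $\CC(E)$.

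Assume that $\CC(Z_m)$ has an extension $L_0(\tau)$ of odd degree with $\CC\subset L_0$. Every map from $\p^1_{L_0}$ to the genus one curve $E_{L_0}$ is constant, so $\CC(E)\subset L_0$. Then the generic fibre is oddly uniruled over $\CC(E)$, which is a contradiction.
\end{proof}

\section{A double cover of a quadric cone}\label{sec:cone}

Fix $n=m+3\geqslant 3$ and consider the $n$ variables $s,x,z,y_1,\dots,y_m$. Give weight $1$ to $s$ and weight $2$ to the others. The functions
\[
1,\ s,\ s^2,\ x,\ z,\ y_1,\ \dots,\ y_m
\]
identify $\A^n$ with an open subset of a quadric of rank $3$ in $\p^{n+1}$. The products of four of them are exactly the monomials of weight at most $8$. So polynomials of weighted degree at most $8$ define quartic sections of this cone.

Put
\[
\eta=x+s^2,\qquad p=z-sx,\qquad e_0=xz+\eta,\qquad e_1=z^2+s\eta,\qquad e=se_0+e_1,
\]
and define
\[
G=4e_0e_1-\eta p^2.
\]
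The next lemma shows that the surface $\{G=0\}\subset\A^3$ has a cuspidal edge along a copy of the curve \eqref{eq:E}.

\begin{lemma}\label{lem:G}
The polynomial $G$ has weighted degree at most $8$ and ordinary degree at most $6$. Moreover,
\begin{align}
sG&=e^2-\tfrac12\,ep^2-\tfrac12\,zp^3,\label{eq:cusp}\\
e&=2s(sx^2+x+s^2)+3sxp+p^2.\label{eq:e}
\end{align}
\end{lemma}

\begin{proof}
The polynomials $e_0,e_1,\eta,p$ have weighted degrees $4,4,2,3$ and ordinary degrees $2,3,2,2$. This gives the first assertion. We have $e_1-se_0=zp$, hence $4se_0e_1=e^2-z^2p^2$ and $2e_1=e+zp$. Therefore
\[
sG=e^2-(z^2+s\eta)p^2=e^2-e_1p^2=e^2-\tfrac12(e+zp)p^2,
\]
which is \eqref{eq:cusp}. Substituting $z=sx+p$ into $e=z(z+sx)+2s\eta$ gives \eqref{eq:e}.
\end{proof}

\begin{proposition}\label{prop:F}
For every $n\geqslant 3$ there is a complex polynomial $F(s,x,z,y_1,\dots,y_{n-3})$ of weighted degree at most $8$ and ordinary degree at most $6$ which is not a square, such that the variety $\{w^2=F\}$ is not oddly uniruled.
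\end{proposition}

\begin{proof}
Since $\kk$ is isomorphic to $\CC$ as a field, it is enough to find such a polynomial over $\kk$. Put
\[
F=G+t^6(s^5+H),\qquad\text{where}\quad H=\tfrac14\,y_1^4-\sum_{j=2}^m y_{j-1}y_j^2.
\]
If $m=0$, we read $y_1$ as $0$ here and below. The degree bounds hold by Lemma \ref{lem:G}. By Lemma \ref{lem:specialization} and Proposition \ref{prop:Z}, it suffices to construct a valuation on the function field of $\{w^2=F\}$ that extends the valuation of $\kk$ and has residue field $\CC(Z_m)$.

Set $\xi=e/t^3$ and $\zeta=p/t^2$. Then $z=sx+t^2\zeta$, and \eqref{eq:e} becomes
\begin{equation}\label{eq:x}
2s(sx^2+x+s^2)+3t^2sx\zeta+t^4\zeta^2-t^3\xi=0.
\end{equation}
So the field $L=\kk(s,x,z,y_1,\dots,y_m)$ has degree at most $2$ over $\kk(s,\xi,\zeta,y_1,\dots,y_m)$. In particular, the $n$ generators of the latter field are algebraically independent. Give this field the Gauss valuation, whose residue field is $\CC(s,\xi,\zeta,y_1,\dots,y_m)$, and extend the valuation to $L$.

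As a quadratic equation for $x$, the equation \eqref{eq:x} has integral coefficients and a unit leading coefficient. Its reduction is $2s$ times the irreducible equation \eqref{eq:E}. Thus the residue field of $L$ is
\[
\overline{L}=\CC(E)(\xi,\zeta,y_1,\dots,y_m),
\]
and $z$ reduces to $sx$. By \eqref{eq:cusp} we have
\[
s\cdot t^{-6}F=\xi^2-\tfrac12\,t\,\xi\zeta^2-\tfrac12\,z\zeta^3+s^6+sH.
\]
So $t^{-6}F$ is a unit whose residue is a polynomial of degree $3$ in $\zeta$. This residue is not a square in $\overline{L}$. Hence $F$ is not a square, and the valuation extends to $L(\sqrt{F})$ with residue field $\overline{L}(\overline{w})$, where
\[
s\overline{w}^2=\xi^2-\tfrac12\,sx\,\zeta^3+s^6+sH.
\]
Put $y_0=\overline{w}-y_1^2/2$. Then $\overline{w}^2-H=P_m$, and the last equation becomes \eqref{eq:Z}. So the residue field is $\CC(Z_m)$.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Corollaries \ref{cor:quadrics} and \ref{cor:hypersurfaces}}\label{sec:proofs}

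Let $F$ be the complex polynomial from Proposition \ref{prop:F}. We rename its variables as $s,x_2,\dots,x_n$.

\begin{proof}[Proof of Theorem \textup{\ref{thm:main}}]
Choose a general point $o\in V$. Choose coordinates $u_1,\dots,u_N$ centred at $o$ on an affine chart of $\p^N$, such that $u_1,\dots,u_n$ are local parameters of $V$. If $V$ is not linear, its second fundamental form at $o$ is non-zero. In that case a linear change of coordinates ensures that on $V$
\[
u_{n+1}=u_1^2+(\text{other monomials of degree at least $2$ in } u_1,\dots,u_n).
\]

Let $\Omega$ be the field of Puiseux series in $t$ over $\CC(s,x_2,\dots,x_n)$; it contains $\kk$. The substitution
\[
u_1=t^2s,\qquad u_i=t^3x_i\quad(2\leqslant i\leqslant n)
\]
in the completed local ring $\CC[[u_1,\dots,u_n]]$ defines an $\Omega$-point of $V$. The elements $s,x_2,\dots,x_n$ are algebraically independent over $\kk$, so this point gives an embedding $\kk(V)\subset\Omega$. The induced valuation of $\kk(V)$ has residue field $\CC(s,x_2,\dots,x_n)$.

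The affine linear functions $1$, $t^{-2}u_1$ and $t^{-3}u_i$ for $2\leqslant i\leqslant n$ reduce to $1$, $s$ and $x_i$. If $V$ is not linear, then in addition $t^{-4}u_{n+1}$ reduces to $s^2$. Every monomial of $F$ is a product of $2d$ of these residues. For non-linear $V$ this follows from the bound on the weighted degree of $F$. For linear $V$ it follows from $\deg F\leqslant 6\leqslant 2d$. Hence there is a polynomial $\widetilde{F}(u_1,\dots,u_N)$ of degree at most $2d$, with coefficients in $\CC[t^{-1}]$, whose restriction to $V$ reduces to $F$.

Let $F'(u_1,\dots,u_N)$ be a complex polynomial of degree $2d$. Choose its coefficients to be algebraically independent over a countable field that contains $k_0$ and all the complex numbers occurring in $\widetilde{F}$ and in our change of coordinates. Then $\widetilde{F}+tF'$ defines a very general hypersurface of degree $2d$ over $\kk$, and its restriction to $V$ still reduces to $F$. The function field of the corresponding double cover is $\kk(V)\big((\widetilde{F}+tF')^{1/2}\big)$. Since $F$ is not a square, our valuation extends to this field with residue field $\CC(s,x_2,\dots,x_n)(\sqrt{F})$.

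By Lemma \ref{lem:specialization} and Proposition \ref{prop:F}, this double cover is not oddly uniruled. In view of Section \ref{subsec:conventions}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor:quadrics}}]
A ruled variety is oddly uniruled, so the assertion follows from Theorem \ref{thm:main} and Lemma \ref{lem:retract}. Double quadrics are the case $V=Q$ and $d=2$.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor:hypersurfaces}}]
Write $F=\Phi(s,s^2,x_2,\dots,x_n)$, where $\Phi(s,\sigma,x_2,\dots,x_n)$ has degree at most $4$. Let $\Phi'$ be a complex polynomial in the same variables, of the given degree, whose coefficients are algebraically independent over the field generated by the coefficients of $\Phi$. Then
\[
(\sigma-s^2)^2-t^2\Phi-t^3\Phi'=0
\]
is an affine equation of a very general hypersurface $X\subset\p^{n+1}_{\kk}$.

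Substitute $\sigma=s^2+tw$ and divide by $t^2$. The result is a polynomial in $w$ whose coefficients are integral for the Gauss valuation of $\kk(s,x_2,\dots,x_n)$, and whose reduction is the irreducible polynomial $w^2-F$. By Hensel's lemma, over the completion it has a quadratic factor with this reduction. This factor defines a valuation of $\kk(X)$ with residue field $\CC(s,x_2,\dots,x_n)(\sqrt{F})$.

By Lemma \ref{lem:specialization} and Proposition \ref{prop:F}, the hypersurface $X$ is not oddly uniruled. As in Section \ref{subsec:conventions}, the same then holds for every very general complex hypersurface of this degree. The remaining assertions follow from Lemma \ref{lem:retract}.
\end{proof}

\begin{thebibliography}{BBPZ26}

\bibitem[AM72]{AM} M. Artin and D. Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. (3) \textbf{25} (1972), 75--95.

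\bibitem[BBPZ26]{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka and Z. Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[CS24]{CS} N. Chen and D. Stapleton, \emph{Rational endomorphisms of Fano hypersurfaces}, Selecta Math. (N.S.) \textbf{30} (2024).

\bibitem[CT18]{CT} J.-L. Colliot-Th\'el\`ene, \emph{Non rationalit\'e stable d'hypersurfaces cubiques sur des corps non alg\'ebriquement clos}, in: $K$-theory (Mumbai, 2016), Hindustan Book Agency, 2018.

\bibitem[CTP16]{CTP} J.-L. Colliot-Th\'el\`ene and A. Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016), 371--397.

\bibitem[EKM08]{EKM} R. Elman, N. Karpenko and A. Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Amer. Math. Soc., 2008.

\bibitem[Ful98]{Fulton} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

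\bibitem[HPT19]{HPT} B. Hassett, A. Pirutka and Yu. Tschinkel, \emph{A very general quartic double fourfold is not stably rational}, Algebr. Geom. \textbf{6} (2019), 64--75.

\bibitem[Hot26]{Hotchkiss} J. Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[KM03]{KM} N. Karpenko and A. Merkurjev, \emph{Essential dimension of quadrics}, Invent. Math. \textbf{153} (2003), 361--372.

\bibitem[Kol95]{Kollar} J. Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem[Kuz23]{Kuznetsova} A. Kuznetsova, \emph{Double covers of smooth quadric threefolds with Artin--Mumford obstructions to rationality}, arXiv preprint, 2023.

\bibitem[LS24]{LS} J. Lange and S. Schreieder, \emph{On the rationality problem for low degree hypersurfaces}, arXiv preprint, 2024.

\bibitem[Mor75]{Mori} S. Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. \textbf{15} (1975), 619--646.

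\bibitem[Ohm83]{Ohm} J. Ohm, \emph{The ruled residue theorem for simple transcendental extensions of valued fields}, Proc. Amer. Math. Soc. \textbf{89} (1983), 16--18.

\bibitem[PS16]{PS} V. Przyjalkowski and C. Shramov, \emph{Double quadrics with large automorphism groups}, Proc. Steklov Inst. Math. \textbf{294} (2016), 154--175.

\bibitem[Sch19]{Schreieder} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

\bibitem[Tot16]{Totaro} B. Totaro, \emph{Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. \textbf{29} (2016), 883--891.

\bibitem[Voi15]{Voisin} C. Voisin, \emph{Unirational threefolds with no universal codimension 2 cycle}, Invent. Math. \textbf{201} (2015), 207--237.

\bibitem[Voi26]{Voisin26} C. Voisin, \emph{On the stable birational type of Fano threefolds}, arXiv:2611.14417.

\bibitem[ZS60]{ZS} O. Zariski and P. Samuel, \emph{Commutative algebra}, Vol. II, Van Nostrand, 1960.

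\end{thebibliography}

\end{document}
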